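\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Cb}{\mathbf C}
\newcommand{\Qb}{\mathbf Q}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Dt}{\widetilde{\mathcal D}}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\newcommand{\hf}{\mathfrak h}
\newcommand{\tf}{\mathfrak t}
\newcommand{\nf}{\mathfrak n}
\newcommand{\af}{\mathfrak a}
\newcommand{\pf}{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
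\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Irreducibility of function subspaces on spherical\\ and singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
B\"ogvad and K\"allstr\"om proved that, on a regular affine variety, a
finite-dimensional space of sections of a vector bundle is irreducible under
the differential operators that preserve it. We prove this for all torsion
free sheaves on every spherical variety, which may be projective or singular,
on every affine variety with spherical singularities, and on their reductive
quotients. In particular, affine spherical varieties are $D$-simple.
Conversely, we show that a normal $D$-simple affine variety has a small klt
model, and that it is of klt type if it is $\Qb$-Gorenstein or of log
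canonical type. The last statement proves a conjecture of Mallory.
\end{abstract}

\section{Introduction}

Let $V$ be a finite-dimensional space of sections of a sheaf $M$ on a variety
$X$, and let $\Dc^V(M)$ be the sheaf of differential operators on $M$ that
preserve $V$. These rings come from the theory of quasi-exactly solvable
models, and the basic question is whether they have enough global sections to
make $V$ irreducible. Kamran, Milson and Olver \cite{KMO} treated domains in
$\mathbf R^n$. The algebraic theorem is due to B\"ogvad and K\"allstr\"om
\cite[Th.~3.3.3]{BK}: if $X$ is regular and affine and $M$ is locally free,
then the sequence
\begin{equation}\label{main}
0\to\Gamma(X,\Ann V)\to\Gamma(X,\Dc^V(M))\to\End_\Cb(V)\to0
\end{equation}
is exact. Regularity is used to split the Taylor map locally, and affineness to
glue. For projective $X$ they point out that the question is hard, and they
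discuss two cases, flag varieties and toric varieties.

Further cases have since been settled one at a time. For projective $X$,
Tchoudjem \cite{Tc} and Dejoncheere \cite{De} studied line bundles on some
wonderful varieties of small rank. For singular $X=\Spec R$ the question amounts
to whether $R$ is \emph{$D$-simple}, that is, simple over its ring of
differential operators $\Dc(R)$. This holds for direct summands of regular rings
\cite{Sm}, hence for toric rings (see also \cite{Mu}). Levasseur and Stafford
\cite{LS} proved it for the basic affine space and for normal $S$-varieties
with boundary of codimension at least two; see also \cite{Hsu}. The flag, toric
and wonderful varieties and these $S$-varieties are all spherical.

$D$-simplicity fails for the cone over a plane cubic \cite{BGG}. Mallory
\cite{Ma}, answering a question of Hsiao \cite{Hs}, showed that it can fail for
klt singularities. In the other direction he proved that a normal
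$\Qb$-Gorenstein $D$-simple ring is klt, provided that it is graded, is generated
in degree one and has an isolated singularity. He asked whether $D$-simple log
canonical singularities are klt \cite[Rem.~8.5]{Ma}. Kim
\cite[Conj.~1.2]{Kim} states this as the conjecture that a $D$-simple affine
variety of log canonical type is of klt type. It was known for finitely
generated anticanonical algebras, conditionally on the conjecture that log
canonical singularities have dense $F$-pure type \cite[Th.~5.27]{BJN}. Kim
\cite{Kim} obtains klt type for a $D$-simple generic fibre of a family with a
dense set of klt type fibres.

The paper is organised as follows. In Section~2 we show that (\ref{main}) is
exact for all $M$ and $V$ precisely when $X$ has one splitting property. This
property passes to open subsets and to reductive quotients.

Section~3 contains the main result, Theorem~\ref{mainthm}. \emph{The sequence
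(\ref{main}) is exact, for every torsion free coherent $M$ and every $V$, on
every spherical variety, on every affine variety with spherical singularities,
on their open subsets, and on good quotients of these by reductive groups.}
Regular affine varieties are a special case. The key step is
Theorem~\ref{lift}, a lifting theorem for vectors fixed by a spherical
subgroup, which we derive from the positivity in the Bernstein--Sato equation
on the flag variety. Knop's invariant operators then remove the poles along the
boundary.

Section~4 shows how far the hypotheses can be weakened. A single operator,
sending to $1$ a function that vanishes on the singular locus, forces a normal
affine variety to have a small klt model (Theorem~\ref{small}). So \emph{normal
$\Qb$-Gorenstein $D$-simple varieties are klt}, with no assumption on gradings
or on the singular locus. For normal affine surfaces this gives a complete
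answer: irreducibility always holds if and only if the singularities are
quotient singularities. Theorem~\ref{lc} proves Mallory's conjecture, with no
$\Qb$-Gorenstein or finite generation hypothesis. Proposition~\ref{proj} gives
a necessary condition for smooth projective varieties.

We fall short of a full description in two ways. We have not proved that
\emph{every} normal $D$-simple variety is of klt type, and from dimension three
on a gap remains between our sufficient and our necessary conditions. Also,
unlike \cite{BK}, we give no bound on the order of the operators.

\smallskip
\emph{Notations and assumptions}: Varieties are integral, separated and defined
over $\Cb$. A spherical variety is a normal variety with an action of a
connected reductive group $G$ such that a Borel subgroup has an open orbit. A
normal variety has \emph{spherical singularities} if each closed point has an
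\'etale neighbourhood in common with a point of some spherical variety. For the
singularities of pairs we follow \cite{KM}. A normal variety $X$ is of \emph{klt
type} (of \emph{lc type}) if $(X,\Delta)$ is klt (log canonical) for some
effective $\Qb$-divisor $\Delta$.

\section{Differential operators preserving $V$}

\subsection{Generalities}
We regard a differential operator between torsion free coherent sheaves as an
operator between their generic fibres that takes local sections to local
sections. The next definition is modelled on global $F$-regularity.

\begin{defn}
A variety $X$ is \emph{$D$-split} if for every coherent sheaf $\Fc$ with
$\Oc_X\subset\Fc\subset\Cb(X)$ there is a differential operator
$P:\Fc\to\Oc_X$ with $P(1)=1$.
\end{defn}

\begin{prop}\label{crit}
The following are equivalent, where $M$ runs over the torsion free coherent
sheaves and $V$ over the non-zero finite-dimensional subspaces of $\Gamma(X,M)$:
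\begin{enumerate}
\item $X$ is $D$-split;
\item $\Gamma(X,\Dc(M))\to\Hom_\Cb(V,\Gamma(X,M))$ is always surjective;
\item the sequence (\ref{main}) is always exact;
\item $V$ is always simple over $\Gamma(X,\Dc^V(M))$.
\end{enumerate}
If $X=\Spec R$, they hold if and only if $R$ is $D$-simple.
\end{prop}

\begin{proof}
$(1)\Rightarrow(2)$: Let $s,t\in\Gamma(X,M)$ with $s\ne0$. Choose a
$\Cb(X)$-linear form $\phi$ on the generic fibre of $M$ with $\phi(s)=1$, and
choose $P$ for $\Fc=\phi(M)$. The operator $x\mapsto P(\phi(x))t$ on $M$ sends
$s$ to $t$. Hence $\Gamma(X,M)$ is a simple module. It has countable dimension,
so its endomorphisms are scalars, and Jacobson's density theorem gives (2).

$(2)\Rightarrow(3)\Rightarrow(4)$ is clear.

$(4)\Rightarrow(1)$: Take $M=\Fc\oplus\Oc_X$ and let $V$ be spanned by $(1,0)$
and $(0,1)$. Some operator sends the first vector to the second. Its component
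$\Fc\to\Oc_X$ is the required $P$.

If $X=\Spec R$, each $\Fc$ lies in some $c^{-1}R$. The operators
$c^{-1}R\to R$ fixing $1$ correspond, by composition with $c^{-1}$, to the
elements of $\Dc(R)$ sending $c$ to $1$.
\end{proof}

\subsection{Permanence}
Part (3) below is the argument of \cite[Prop.~3.1]{Sm}.

\begin{lemma}\label{perm}
\begin{enumerate}
\item An open subset of a $D$-split variety is $D$-split.
\item A normal variety is $D$-split if it has a $D$-split open subset whose
complement has codimension $\ge2$.
\item Let $g:Y\to X$ be dominant, and assume that $\Oc_X\to g_*\Oc_Y$ has an
$\Oc_X$-linear retraction. If $Y$ is $D$-split, so is $X$. This applies to good
quotients by reductive groups.
\item A normal affine variety is $D$-split if each closed point has an \'etale
neighbourhood in common with a point of a $D$-split variety.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend $\Fc$ to a coherent subsheaf of $\Cb(X)$ containing $\Oc_X$.
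For (2), use that regular functions extend across the complement. For (3), take
the composition $\Fc\to g_*(\Fc\Oc_Y)\xrightarrow{P}g_*\Oc_Y\to\Oc_X$.

(4): Let $R\to R'\leftarrow R''$ be \'etale maps of domains, where $R$ is the
given ring, $\Spec R'$ is a neighbourhood of the point $x$, and $R''$ is
$D$-simple. Operators extend along \'etale maps and each non-zero ideal of $R'$
meets $R''$ non-trivially, so $R'$ is $D$-simple. Let $I\subset R$ be a non-zero
$\Dc(R)$-stable ideal. Since $\Dc(R')=R'\otimes_R\Dc(R)$, the ideal $IR'$ is
$\Dc(R')$-stable. Hence $IR'=R'$, and $I$ does not vanish at $x$.
\end{proof}

\section{Spherical varieties}

\subsection{Localisation}
Let $B=TN$ be a Borel subgroup of $G$, let $\rho$ be the half sum of the positive
roots, and let $\pi:G/N\to\Bc=G/B$ be the projection. We recall some facts about
$\Dt=(\pi_*\Dc_{G/N})^T$ from \cite{BB1,BB2}. It contains $S=\Cb[\tf^*]$ as a
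central subalgebra, and a local section of $\pi$ identifies it with
$\Dc_\Bc\otimes S$. Its specialisation at a weight $\lambda$ acts on the line
bundle $\Lc_\lambda$, normalised to be globally generated when $\lambda$ is
dominant. The ring $S$ is free over the centre $Z$ of $U(\g)$, and
$\Gamma(\Bc,\Dt)=U(\g)\otimes_ZS$.

For a $\g$-module $M$ put $\widetilde M=\Dt\otimes_{U(\g)}M$. This is a quotient
of $\Oc_\Bc\otimes M$, with fibre $M/\nf M$ at the base point. The trivial module
gives $\Oc_\Bc$. Let $S_0$ be the local ring of $S$ at $0\in\tf^*$. We need the
Beilinson--Bernstein theorem over $S_0$. Their proof applies, and we recall it.

\begin{lemma}\label{bb}
The map $M\otimes_ZS_0\to\Gamma(\Bc,\widetilde M)\otimes_SS_0$ is an isomorphism.
\end{lemma}

\begin{proof}
It suffices to show that $H^i(\Bc,\Nc)\otimes_SS_0=0$ for $i>0$ and all
quasi-coherent $\Dt$-modules $\Nc$. For then both sides are right exact in $M$,
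commute with direct sums, and agree on $U(\g)$.

A class $\gamma\in H^i(\Bc,\Nc)$ comes from an $\Oc$-coherent subsheaf. By Serre
vanishing it dies under $\Nc\to\Nc\otimes\Lc\otimes\Gamma(\Bc,\Lc)^*$ for some
ample homogeneous $\Lc$. The cokernel of this injection is filtered by sheaves
$\Nc\otimes\Lc_\nu$, where each $\nu$ is a non-zero sum of positive roots. The
Casimir element $C$ acts on $\Nc\otimes\Lc_\nu$ through $q_\nu\in S$, where
$q_\nu(\lambda)=|\lambda+\nu+\rho|^2-|\rho|^2$. So $\prod_\nu(C-q_\nu)$ maps the
target into $\Nc$, and acts on $\Nc$ as $q=\prod_\nu(q_0-q_\nu)$. Hence
$q\gamma=0$. Finally $q(0)\ne0$, because $|\nu+\rho|>|\rho|$.
\end{proof}

\subsection{Lifting invariant vectors}
We use the theorem of Sabbah and Gyoja \cite{Sa,Gy} (see also \cite{BVWZ}). Let
$f_1,\dots,f_r$ be non-zero regular functions on a smooth affine variety $U$,
with product $h$, and write $f^s=\prod f_i^{s_i}$. Then
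\begin{equation}\label{bs}
b_U(s)f^s\in\Dc_U[s]\,hf^s,
\end{equation}
where $b_U$ is a product of factors $\sum a_is_i+a$ with $a_i\ge0$ and $a>0$.

A $(\g,H)$-module is a $\g$-module with a compatible rational action of $H$
whose differential is the action of $\hf\subset\g$.

\begin{thm}\label{lift}
Let $G/H$ be spherical and quasi-affine, and let $\epsilon:M\to\Cb$ be a
surjection of $(\g,H)$-modules onto the trivial module. Then $\epsilon(M^H)=\Cb$.
\end{thm}

\begin{proof}
Choose $B$ so that $\Omega=HB/B$ is open in $\Bc$. Let $\tf_0$ be the image of
$\hf\cap\mathfrak b$ in $\tf$, and $\af^*\subset\tf^*$ its annihilator. Since
$G/H$ is quasi-affine, some non-zero regular $B$-eigenfunction vanishes outside
the open $B$-orbit, and every rational eigenfunction is a quotient of regular
ones. Transporting by $g\mapsto g^{-1}$, we find $H$-invariant
$T$-eigenfunctions $f_1,\dots,f_r$ on $G/N$ with two properties. Their weights
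form a basis of $\af^*$, and their product $h$ vanishes exactly outside
$\pi^{-1}\Omega$. The basis identifies $S/\tf_0S$ with $\Cb[s_1,\dots,s_r]$.

Cover $\Bc$ by finitely many affine sets $U$ over which $\pi$ has a section, and
use the sections to regard the $f_i$ as functions on $U$. Differentiation on
$G/N$ makes the sheaves $\Oc_U[h^{-1},s]f^s$ into one $\Dt$-module $\Pc$. It has
the global section $f^s$, which is killed by $\hf$ and $\tf_0$. The submodules
$\Dc_U[s]h^kf^s$ glue to $\Pc_k\subset\Pc$.

a) \emph{A map over $\Omega$.} On $\Omega$ the algebra $\hf$ spans the tangent
bundle, and the kernel of $\Oc_\Omega\otimes\hf\to T_\Omega$ maps onto
$\Oc_\Omega\otimes\tf_0\subset\Dt$. So $\Dt/\Dt\hf$ is a cyclic
$\Oc_\Omega[s]$-module there, and its surjection onto $\Pc|_\Omega$ is an
isomorphism.

The connected group $H\cap N$ acts trivially on $M/\nf M$, so $H\cap B$ acts
through a diagonalisable group. Hence $M/\nf M$ has an $(H\cap B)$-fixed vector
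on which $\epsilon$ is $1$. This vector defines an $H$-invariant section $n$ of
$\widetilde M$ over $\Omega$, mapping to $1$ under
$\tilde\epsilon:\widetilde M\to\Oc_\Bc$. As $\hf n=0$, there is a $\Dt$-linear map
$\varphi:\Pc|_\Omega\to\widetilde M|_\Omega$ with $\varphi(f^s)=n$.

b) \emph{For large $k$, the map $\varphi$ extends to $\Pc_k\to\widetilde M$.}
(This is the familiar description of $j_!$ by means of $f^s$; cf.\ \cite{BB2}.)
Work on one $U$, and lift the variables $s_i$ to $\tf$. Choose
$\tilde n\in\widetilde M(U)$ restricting to $h^{k_0}n$ for some $k_0$. Let
$A_1(s),\dots,A_p(s)$, of order $\le d$, generate the annihilator of $f^s$ in
$\Dc_U[s]$. The annihilator of $h^kf^s$ in $\Dt$ is generated by $\tf_0$ and the
$A_i(s+k)$, where $k$ is added to every variable. By the Leibniz rule
\[
A_i(s+k)\,h^{k-k_0}=h^{k-k_0-d}\sum_jk^jA_{ij},
\]
with finitely many $A_{ij}\in\Dc_U[s]$ that do not depend on $k$. The left side
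kills $h^{k_0}f^s$ for all large $k$, so each $A_{ij}$ does. Therefore the
sections $A_{ij}\tilde n$ vanish on $\Omega$, as does $\tf_0\tilde n$, and they
are all killed by a power of $h$. It follows that
$h^kf^s\mapsto h^{k-k_0}\tilde n$ is well defined for large $k$.

On an overlap, the values of two such extensions at $h^kf^s$ differ by a section
killed by a power of $h$. So the extensions agree after increasing $k$.

c) \emph{Conclusion.} Put $b(s)=\prod_U\prod_{j=0}^{k-1}b_U(s+j)$. By (\ref{bs})
we have $b(0)\ne0$, and $bf^s$ is a global section of $\Pc_k$. Its image is a
global section of $\widetilde M$ which is killed by $\hf$ and which
$\tilde\epsilon$ maps to $b(0)$. By Lemma~\ref{bb} and the flatness of $S_0$ over
$Z$, it lies in $(M\otimes_ZS_0)^\hf=M^\hf\otimes_ZS_0$. Hence
$\epsilon(M^\hf)\ne0$. Now average over the component group of $H$.
\end{proof}

\begin{cor}\label{orbit}
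Let $G/H$ be as above and let $V\ne0$ be a finite-dimensional $G$-submodule of
$\Cb[G/H]$. There are $e_i\in V$ and differential operators $P_i$ on $G/H$ with
$\sum P_i(e_i)=1$.
\end{cor}

\begin{proof}
Let $x$ be the base point. The fibre of the equivariant sheaf
$\Dc_{G/H}\otimes_\Cb V$ at $x$ is
$M=\varinjlim_j(\Oc_x/\mathfrak m_x^j)^*\otimes V$. This is a $(\g,H)$-module, and
$\epsilon(\delta\otimes e)=\delta(e)$ is a non-zero invariant linear form on it.
An $H$-fixed vector on which $\epsilon$ is $1$ extends to a $G$-invariant section
$\sum P_i\otimes e_i$. The function $\sum P_i(e_i)$ is $G$-invariant and takes the
value $1$ at $x$.
\end{proof}

\subsection{The action of $\Dc^V$}
For $G/H$ spherical and quasi-affine, $\Cb[G/H]=\bigoplus V_\lambda$ is
multiplicity free, and the highest weights $\lambda$ span $\af^*$. A
$G$-invariant valuation $v$ takes a constant value $v(\lambda)$ on
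$V_\lambda\setminus\{0\}$, and this is linear in $\lambda$. We use two results on
the little Weyl group $W_X$. It is a subgroup of the Weyl group, and the action
$w\bullet\lambda=w(\lambda+\rho)-\rho$ of its elements preserves $\af^*$.
\begin{enumerate}
\item[(K1)] Every polynomial $z$ on $\af^*$ that is invariant for this action
comes from a differential operator on $G/H$, acting on $V_\lambda$ as the scalar
$z(\lambda)$ \cite{Kn1}.
\item[(K2)] $W_X$ acts on the real span of the weights as a reflection group.
The invariant valuations generate a closed chamber of it, which contains the
projection of the antidominant chamber \cite{Br,Kn2}.
\end{enumerate}
In (K2) we have identified weights and coweights by an invariant scalar product.

\begin{thm}\label{affine}
The coordinate ring $R$ of an affine spherical variety $X$ is $D$-simple.
\end{thm}

\begin{proof}
A non-zero $\Dc(R)$-stable ideal $I$ is stable under $\g$, hence under $G$. Let
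$G/H\subset X$ be the open orbit. Corollary~\ref{orbit} gives $e_i\in I$ and
operators $P_i$ on $G/H$ with $\sum P_i(e_i)=1$.

Let $v_1,\dots,v_p$ be the valuations of the $G$-stable prime divisors of $X$.
By normality, $R$ is the sum of the $V_\lambda$ with all $v_l(\lambda)\ge0$. The
$P_i$ have poles of finite order along these divisors. So there is an integer
$a$ such that each $P_i(R)$ lies in the sum of the $V_\lambda$ with all
$v_l(\lambda)\ge-a$. Put
\[
z(\lambda)=\prod_{l=1}^p\prod_{j=1}^a\prod_{w\in W_X}\bigl(v_l(w\bullet\lambda)+j\bigr).
\]
By (K1) this defines a differential operator. The factors with $w=1$ show that
it kills $V_\lambda$ when $-a\le v_l(\lambda)<0$ for some $l$. Hence
$zP_i\in\Dc(R)$, and $I$ contains $\sum zP_i(e_i)=z(0)$.

Let $\bar\rho$ be the orthogonal projection of $\rho$ to $\af^*$. Since
$w\rho-\rho\in\af^*$, we have $w\bullet0=w\bar\rho-\bar\rho$. By (K2), $v_l$ and
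$-\bar\rho$ lie in one closed chamber, so $(v_l,-w\bar\rho)\le(v_l,-\bar\rho)$.
This says that $v_l(w\bullet0)\ge0$. Therefore $z(0)>0$ and $I=R$.
\end{proof}

\begin{thm}\label{mainthm}
Let $Y$ be an open subset of a spherical variety, or of an affine variety with
spherical singularities. Let $X$ be $Y$, or a good quotient of $Y$ by a reductive
group. Then for every torsion free coherent sheaf $M$ on $X$ and every
finite-dimensional $V\subset\Gamma(X,M)$ the map
\[
\Gamma(X,\Dc(M))\to\Hom_\Cb(V,\Gamma(X,M))
\]
is surjective. In particular, (\ref{main}) is exact, and $\Gamma(X,M)$ is zero or
a simple $\Gamma(X,\Dc(M))$-module.
\end{thm}

\begin{proof}
By Proposition~\ref{crit} and Lemma~\ref{perm} (1), (3), (4), it suffices to show
that a spherical variety $X$ is $D$-split.

Assume first that $X$ is projective, and let $\Lc$ be an ample $G$-linearised
line bundle. The cone $\Spec\bigoplus_k\Gamma(X,\Lc^k)$ is spherical for
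$G\times\Cb^*$, so it is $D$-split by Theorem~\ref{affine}. As $X$ is the
quotient of the punctured cone by $\Cb^*$, it is $D$-split too.

In general, the equivariant Chow lemma and completion theorem \cite{Su} show
that, after removing a closed subset of codimension $\ge2$, the variety $X$
becomes an open subset of a projective spherical variety. Apply
Lemma~\ref{perm} (1), (2).
\end{proof}

\begin{remark}
Regular varieties have spherical singularities, so the theorem contains the
exactness statement of \cite[Th.~3.3.3]{BK} over $\Cb$. It also shows that the
hypothesis of \cite[Th.~3.3.6]{BK} always holds for these $X$ and $M$, giving
$\Dc^V(M)=\Gamma(X,\Dc^V(M))+\Ann V$. The open orbit of the Borel subgroup cannot
be replaced by orbits of codimension one, as the cubic cone \cite{BGG} with its
$\Cb^*$-action shows.
\end{remark}

\section{Singularities}
Until Section~4.4, $X=\Spec R$ is normal of dimension $n$. Normality is needed,
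since the cuspidal curve is $D$-simple.

\subsection{Poles along exceptional divisors}
Fix $0\ne P\in\Dc(R)$ of order $m$. Let $f:Y\to X$ be projective and birational,
with $Y$ normal and $\Qb$-factorial, and let $E=\sum E_i$ be the sum of all
exceptional prime divisors. Near the generic point of $E_i$ choose coordinates
with $E_i=\{y_1=0\}$, and write
\[
P=\sum_\alpha p_\alpha(y_1\partial_1)^{\alpha_1}\partial_2^{\alpha_2}\cdots\partial_n^{\alpha_n}.
\]
Put $F_i=-\min_\alpha\ord_{E_i}(p_\alpha)$ and $F=\sum F_iE_i$. The logarithmic
vector fields do not lower the order along $E_i$, so
\begin{equation}\label{pole}
P(c)=1\quad\Longrightarrow\quad F_i\ge\ord_{E_i}(c).
\end{equation}

We use a theorem of Campana and P\u aun \cite[Th.~1.3]{CP}. Let $(\Phi',\Delta')$
be a smooth projective pair, where $\Delta'$ has simple normal crossings and
rational coefficients in $[0,1]$. On an adapted finite cover $\pi$ of $\Phi'$
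there is an orbifold tangent bundle $\mathcal T$. Near a general point of a
component $\{z=0\}$ with coefficient $b$, it is spanned by $z^b\partial_z$ and the
other coordinate fields. If $K_{\Phi'}+\Delta'$ is pseudo-effective, then every
quotient of a tensor power of $\mathcal T^*$ has non-negative degree on
$\pi^*\alpha$, for each movable curve class $\alpha$.

\begin{lemma}\label{key}
Let $(Y,E+\Theta)$ be dlt, where $\Theta\ge0$ and $\lfloor\Theta\rfloor=0$. Let
$\Phi$ be a component of a very general fibre of $E_i\to f(E_i)$. If
$(K_Y+E+\Theta)|_\Phi$ is pseudo-effective, then so is $(F+m\Theta)|_\Phi$.
\end{lemma}

\begin{proof}
We use adjunction for dlt pairs \cite[Ch.~16--17]{FA}. The variety $\Phi$ is
normal, $(K_Y+E)|_\Phi=K_\Phi+\Delta_0$, and $(\Phi,\Delta_0+\Theta|_\Phi)$ is log
canonical. Outside a subset of codimension two in $\Phi$, the pair $(Y,E)$ has
one of two local analytic forms. It has normal crossings, or it is
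$(\Cb^2/\mu_r\times\Cb^{n-2},\{y_1=0\})$ with $\mu_r$ acting freely on
$\Cb^2\setminus\{0\}$. The coefficient $b$ of $\Delta_0$ is $1$ where $E_i$ meets
another component of $E$, it is $1-1/r$ along the quotient singularities, and it
is $0$ elsewhere.

Work on the smooth charts $\hat Y\to Y$ so obtained, which are \'etale in
codimension one, and let $\hat\Phi$ be the preimage of $\Phi$. On $\hat Y$ the
operator $P$ is a section of $\Oc(F)\otimes\Dc^m(-\log E)$, since this is true in
codimension one. By the definition of $F_i$ its restriction to $\hat\Phi$ is not
zero. The graded pieces of the order filtration are
$\Sym^jT_{\hat Y}(-\log E)$ with $j\le m$.

Next, $T_{\hat Y}(-\log E)|_{\hat\Phi}$ has a canonical filtration with three
quotients: the trivial bundle spanned by $y_1\partial_1$, the logarithmic tangent
bundle $\mathcal T_0$ of $\hat\Phi$, and the trivial bundle given by the tangent
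space of $f(E_i)$. A component of the leading term of $P$ is therefore a
non-zero section $\tau$ of $\Sym^j\mathcal T_0\otimes\Oc(F)$, for some $j\le m$,
compatible with all charts. In coordinates on $\Phi$, the bundle $\mathcal T_0$ is
spanned by $z^b\partial_z$ and the other coordinate fields.

Let $\mu:\Phi'\to\Phi$ be a log resolution. Let $\Delta'$ be the strict transform
of $\Delta_0+\Theta|_\Phi$ plus the reduced exceptional divisor. Then
$K_{\Phi'}+\Delta'$ is pseudo-effective, because the pair is log canonical. Where
$\Theta|_\Phi$ has coefficient $\theta$, we have
$z^b\partial_z=z^{-\theta}\cdot z^{b+\theta}\partial_z$. So for divisible $l$ the
power $\tau^l$ is a non-zero section of
\[
\mathcal T^{\otimes jl}\otimes\pi^*\Oc(D),\qquad D=l\mu^*\bigl((F+j\Theta)|_\Phi\bigr)+\Xi,
\]
for some effective $\mu$-exceptional divisor $\Xi$.

If $j=0$, then $D$ is effective up to $\Qb$-linear equivalence. If $j>0$, we get
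a non-zero map $(\mathcal T^*)^{\otimes jl}\to\pi^*\Oc(D)$. Then $D\cdot\alpha\ge0$
for all movable $\alpha$, and $D$ is pseudo-effective by \cite{BDPP}. Push
forward to $\Phi$, and add the effective divisor $(m-j)\Theta|_\Phi$.
\end{proof}

\begin{remark}
Symbols were first used to obstruct $D$-simplicity in \cite{BGG}, and were
combined with generic semipositivity in \cite{BJN,Ma}. When $X$ is already known
to be klt, Kim \cite[\S2.3]{Kim} bounds the poles of an operator along a Koll\'ar
component by a related slope argument, which he adapts from work of Xu and Zhuang.
\end{remark}

\subsection{Small klt models}
We use the minimal model program in the following form \cite{BCHM}. Let $W\to X$
be a log resolution obtained by blowing up centres of codimension $\ge2$. It
carries an effective exceptional divisor $u'$ with $-u'$ ample. Let $\Theta_0$ be
semiample and $H$ ample on $W$, both represented by general effective
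$\Qb$-divisors with small coefficients. Run the $(K_W+E+\Theta_0)$-program over
$X$ with scaling of $H$.

For each rational $\eta>0$ it reaches, in finitely many steps, a $\Qb$-factorial
model $Y_\eta$ on which $(Y_\eta,E+\Theta_0+\eta H)$ is dlt and
$K+E+\Theta_0+\eta H$ is semiample. The sections of the multiples of this divisor
are unchanged, and only finitely many steps contract a divisor. We keep the same
names for divisors and their transforms.

\begin{thm}\label{small}
Assume that $P(c)=1$ for some $P\in\Dc(R)$ and some $c\in R$ vanishing on the
singular locus. Then there is a projective birational morphism $Y\to X$ without
exceptional divisors, where $Y$ is $\Qb$-factorial and klt.
\end{thm}

\begin{proof}
Take $W\to X$ to be an isomorphism over the regular locus, and $\Theta_0=0$. Let
$Y$ be a model reached after the last divisorial contraction. Then $(Y,E)$ is
dlt, and for small $\eta>0$ the divisor $K_Y+E+\eta H$ has no divisor in its
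stable base locus. Hence $(K_Y+E)|_\Phi$ is pseudo-effective for every $E_i$ and
very general $\Phi$. By Lemma~\ref{key}, so is $F|_\Phi$.

Suppose that $E\ne0$. By (\ref{pole}), $F$ is a non-zero effective exceptional
divisor. By the negativity lemma \cite[Lemma~3.6.2]{BCHM}, some $E_i$ is covered
by contracted curves on which $F$ has negative degree. This is a contradiction.
So $E=0$, and $Y$ is klt.
\end{proof}

\begin{cor}\label{klt}
Let $R$ be normal and $D$-simple.
\begin{enumerate}
\item If $K_X$ is $\Qb$-Cartier, then $X$ is klt.
\item If $\bigoplus_{k\ge0}\Oc_X(-kK_X)$ is finitely generated, then $X$ is of klt type.
\item If $X$ is Cohen--Macaulay, then it has rational singularities.
\end{enumerate}
A normal affine surface is $D$-simple if and only if it has quotient singularities.
\end{cor}

\begin{proof}
Let $f:Y\to X$ be as in the theorem. In (1) we have $K_Y=f^*K_X$. In (3), $Y$ has
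rational singularities and $f_*\omega_Y=\omega_X$, so Kempf's criterion applies.

In (2), the Proj of the algebra is a small modification $X'$ with $-K_{X'}$ ample.
It is $D$-split by Lemma~\ref{perm} (1), (2), hence klt by (1). A general member
of $|-kK_{X'}|$, divided by a large $k$, gives a klt boundary on $X$.

For a surface, $f$ is an isomorphism, and klt singularities are quotient
singularities. The converse follows from Lemma~\ref{perm} (3), (4).
\end{proof}

\subsection{Varieties of log canonical type}
If $K_X$ is not $\Qb$-Cartier, the boundary contributes the term $m\Theta$ in
Lemma~\ref{key}, and the negativity lemma no longer applies. We replace it by a
differential inequality for a volume.

Fix a rational $n$-form whose divisor $K_X$ is effective, and use it to define $K$
on all models. Put $\af_k=\Gamma(X,\Oc(-kK_X))\subset R$ and
$v(\af_\bullet)=\inf_kv(\af_k)/k$. For a prime divisor over $X$ with valuation
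$v$, let $a(v)$ be one plus its coefficient in $K$, and put
\[
a_k(v)=a(v)-v(\af_k)/k,\qquad a_\infty(v)=a(v)-v(\af_\bullet).
\]
Then $a_k\le a_{kl}\le a_\infty$. By \cite[Prop.~7.2]{dFH}, $X$ is of klt type (of
lc type) if and only if $a_k>0$ (respectively $a_k\ge0$) for some $k$. These
conditions are local, and can be checked on a log resolution of $\af_k$.

\begin{thm}\label{lc}
If $R$ is $D$-simple and $X$ is of lc type, then $X$ is of klt type.
\end{thm}

\begin{proof}
Suppose not. After shrinking $X$, the closed set where it is not of klt type is
an irreducible $Z$, with ideal $\pf$, generic point $\xi$ and codimension
$d\ge2$. Choose $0\ne c\in\pf$ and $P$ of order $m\ge1$ with $P(c)=1$.

Choose $k_0$ such that $a_{k_0}\ge0$ and such that, outside $Z$, we have
$a_{k_0}>0$ and $\af_{k_0l}=\af_{k_0}^l$ for all $l$. The last condition can be
met because divisorial algebras on a variety of klt type are finitely generated
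\cite{BCHM}. From now on $k$ is a multiple of $k_0$. On a model where the ideals
are invertible, write $\pf\Oc=\Oc(-u)$ and $\af_k\Oc=\Oc(kM_k)$. Then $-u$ and
$M_k$ are semiample. Fix a log resolution $W_0$ of $\pf\af_{k_0}$.

\smallskip
a) \emph{For each $\delta>0$ and all sufficiently divisible $k$,}
\begin{equation}\label{approx}
a_\infty(v)-a_k(v)\le\delta\,\bigl(a_k(v)+v(\pf)\bigr)\quad\text{for all }v.
\end{equation}
This is a standard use of asymptotic multiplier ideals (\cite[\S11.2]{La},
\cite{JM}; cf.\ \cite{Kim}). Let $A_0$ be the log discrepancy function of $W_0$,
and let $J_p$ be the $p$th asymptotic multiplier ideal of $\af_\bullet\Oc_{W_0}$.
For divisible $k$ it is the multiplier ideal of $\af_k^{p/k}$, so
$v(J_p)\ge p\,v(\af_k)/k-A_0(v)$. Subadditivity gives
$v(J_p)\le p\,v(\af_\bullet)$. Hence $a_\infty-a_k\le A_0/p$.

On the other hand, $a_{k_0}(v)+v(\pf)$ is the log discrepancy with respect to a
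normal crossing divisor on $W_0$ whose coefficients are all $<1$. So it is at
least a fixed positive multiple of $A_0(v)$. Taking $p$ large proves
(\ref{approx}).

\smallskip
b) \emph{The models.} Put $\eta_0=1/(24m)$. Take a rational $\delta\in(0,\eta_0)$
and $k$ as in a). Let $W$ be a log resolution of $\pf\af_k$ that dominates $W_0$
and carries a divisor $u'$ as in Section~4.2. On $W$,
\[
K_W+E+M_k=A,\qquad\text{where }A=\sum a_k(E_i)E_i\ge0.
\]
Put $w=u+\varepsilon u'$ and $H=-w$, an ample divisor. We take $\varepsilon>0$ so
small that $w_i\le2u_i$ when $u_i>0$, and $w_i<a_k(E_i)/2$ when $u_i=0$.
(Subscripts denote coefficients along $E_i$.) Run the program with
$\Theta_0\sim_\Qb2M_k$, and put
\[
Q_\eta=K+E+2M_k+\eta H=M_k+A-\eta w,\qquad\delta\le\eta\le\eta_0.
\]
Finitely many models $Y_\eta$ occur. Since $Q_\eta$ pushes forward to $-K_X$, the
sections of $lQ_\eta$ lie in $\af_l$.

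Let $E_i$ be a divisor that is not contracted on $Y_\eta$, with valuation $v$. As
$Q_\eta$ is semiample there, its coefficient along $E_i$ is at most
$-v(\af_\bullet)$. Together with (\ref{approx}) this gives
\[
a_k(v)\le\eta w_i+\delta\,(a_k(v)+u_i).
\]
This is impossible if $u_i=0$. If $u_i>0$, it gives $a_k(v)\le6\eta_0u_i$. So on
$Y_\eta$ all of $E$ lies over $Z$, and by (\ref{pole})
\begin{equation}\label{Fprime}
F':=F-2mA\ \ge\ u/2\ \ge\ w/4 .
\end{equation}

\smallskip
c) \emph{The differential inequality.} Choose $t_1,\dots,t_{n-d}\in R$ giving a
transcendence basis of the residue field of $\xi$. Let $\kappa$ be the algebraic
closure of $\Cb(t_1,\dots,t_{n-d})$ in $\Cb(X)$. The generic fibre $X_\kappa$ is a
geometrically integral variety of dimension $d$, on which $\xi$ is a closed point.
We compute intersection numbers and volumes over $\kappa$. Divisors lying over
$\xi$ are proper, so on $Y_\eta$ we can put
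\[
\psi(\eta)=Q_\eta^{d-1}\cdot w\ \ge0.
\]
This function is piecewise polynomial, with
$\psi'=(d-1)\,H\cdot Q_\eta^{d-2}\cdot w$. It is continuous by the projection
formula, because at a break point $Q_\eta$ has the same pull-back from the
adjacent models.

Apply Lemma~\ref{key} with $\Theta\sim_\Qb2M_k+\eta H=2Q_\eta-2A-\eta H$. The
divisor $H$ is the transform of an ample divisor, so $H|_\Phi$ is
pseudo-effective. Hence so is $(F'+2mQ_\eta)|_\Phi$. Intersect with
$Q_\eta^{d-2}$, multiply by $w_i$, and sum over the $E_i$ that dominate $Z$. Using
$w=-H$ and (\ref{Fprime}), we get
\[
2m\psi\ \ge\ -F'\cdot Q_\eta^{d-2}\cdot w\ =\ H\cdot Q_\eta^{d-2}\cdot F'\ \ge\ \frac{\psi'}{4(d-1)}.
\]
Therefore
\begin{equation}\label{gron}
\psi(\eta)\le e^d\,\psi(\delta)\qquad(\delta\le\eta\le\eta_0).
\end{equation}

\smallskip
d) \emph{Volumes.} Let $\bar W_0$ be a smooth projective closure of
$W_{0,\kappa}$ on which $M_{k_0}$ extends to a $\Qb$-divisor $L_0$, with $L_0$ and
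$L_0-u$ nef and big. To get one, principalise the closure of $\af_{k_0}$ over a
projective closure of $X_\kappa$, and add a large multiple of the hyperplane at
infinity.

Choose $C_0\ge0$ such that $M_{k_0}+C_0u$ has non-negative coefficients along the
divisors of $W_0$ lying over $Z$. Since $\af_k=\af_{k_0}^{k/k_0}$ outside $Z$,
every element of $\af_k$ is a section of $k(M_{k_0}+C_0u)$. As $u$ is exceptional,
it follows that $L=L_0+C_0u$ satisfies
\begin{equation}\label{max}
\vol(L+tu)=\vol(L)\qquad(t\ge0).
\end{equation}

Pull $Q_\eta$ back from $Y_\eta$ to a common model. On $W$ we have
$Q_\eta\ge M_k-2\eta u$, since $A\ge0$ and by the choice of $\varepsilon$. The
right side is semiample, so on the common model
\[
M_{k_0}-u\ \le\ M_k-2\eta u\ \le\ Q_\eta\ \le\ M_{k_0}+C_0u .
\]
For $D=Q_\eta$ or $D=M_k$, the difference $D-M_{k_0}$ is thus supported over
$\xi$, and we put $\bar D=L_0+(D-M_{k_0})\le L$. This divisor is nef. Indeed, it
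is nef on the fibre over $\xi$, and it is the sum of $L_0-u$ and an effective
divisor in that fibre. The function $\phi(\eta)=\bar Q_\eta^{\,d}$ satisfies
$\phi'=-d\psi$.

Now let $\delta\to0$, with $k$ more and more divisible. The mobile part of $|kL|$
is at most $k\bar M_k$, so $\bar M_k^d\to\vol(L)$ by Fujita approximation
\cite[Th.~11.4.11]{La}. Also $\phi(\delta)\ge\vol(\bar M_{k'}-2\delta u)$ for each
fixed $k'$ with $k_0\mid k'\mid k$. Hence $\phi(\delta)\to\vol(L)$.

By (\ref{max}) and the Morse inequality of \cite[Cor.~3.4]{BFJ},
\[
\vol(L)\ \ge\ \vol(\bar Q_\delta+tu)\ \ge\ \phi(\delta)+d\,t\,\bar Q_\delta^{\,d-1}\cdot u-Ct^2\qquad(0\le t\le1).
\]
Here $C$ depends only on an ample class on $\bar W_0$ that dominates $L$ and
stays nef after adding $\pm u$. It follows that
$\psi(\delta)\le2\,\bar Q_\delta^{\,d-1}\cdot u\to0$. By (\ref{gron}), $\psi\to0$
uniformly, and so
\begin{equation}\label{limit}
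\phi(\eta_0)\to\vol(L).
\end{equation}

\smallskip
e) \emph{Conclusion.} Let $v=\ord_G$, where $G$ is a prime divisor centred at
$\xi$, and suppose that $\theta=\eta_0v(\pf)-a_\infty(v)>0$. The pair $(W,E)$ is
log canonical, so $v(K_W+E)\le a(v)$. Hence every section $s$ of $lQ_{\eta_0}$
satisfies
\[
v(s)/l\ \ge\ 2v(\af_\bullet)+\eta_0v(\pf)-a(v)\ =\ v(\af_\bullet)+\theta .
\]
The divisors $\bar M_k\le L$ are nef and big, so the asymptotic order of
vanishing $\sigma$ of $L$ along $G$ is at most $v(L)+v(\af_\bullet)$. On a fixed
model containing $G$ we get
\[
\phi(\eta_0)\le\vol\bigl(L-(\sigma+\theta)G\bigr)<\vol(L).
\]
The strict inequality holds by \cite[Th.~A]{FKL}: subtracting an effective
divisor lowers the volume of a big divisor unless it lies in the negative part.
The middle term does not depend on $k$ or $\delta$, so this contradicts
(\ref{limit}).

Thus $a_\infty(v)\ge\eta_0v(\pf)$ for all $v$ centred at $\xi$. By (\ref{approx})
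with $\delta<\eta_0$, we have $a_k(v)>0$ for these $v$. The same holds for all $v$
whose centre is not contained in $Z$. So $X$ is of klt type near $\xi$, a
contradiction.
\end{proof}

\begin{remark}
The inequality $A\ge0$ is what makes $\phi(\delta)$ tend to $\vol(L)$. We do not
know how to remove the hypothesis that provides it. By Corollary~\ref{klt} and
Theorem~\ref{lc}, a normal $D$-simple variety that is not of klt type would have
to be neither of lc type nor have a finitely generated anticanonical algebra.
\end{remark}

\subsection{Projective varieties}

\begin{prop}\label{proj}
A smooth projective $D$-split variety $X$ of positive dimension is rationally
connected, and $-K_X$ is big.
\end{prop}

\begin{proof}
Let $\alpha\ne0$ be a movable curve class. Let $\mathcal G\subset T_X$ be the part
of the Harder--Narasimhan filtration with positive slopes, and put
$\mathcal Q=T_X/\mathcal G$. We use that maximal and minimal slopes are additive
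under tensor products \cite[\S2]{CP}. It shows that $\mathcal G$ is closed under
brackets. If $\mathcal G\ne0$, its leaves are algebraic with rationally connected
closures \cite[Th.~1.1]{CP}. Let $K'\subset\Cb(X)$ be its field of first
integrals.

Let $g\in K'$ have polar divisor $D$, and choose $P:\Oc(D)\to\Oc$ with $P(1)=1$.
Both $P$ and $P\circ g$ are global operators on $\Oc_X$. The class of $P$ in
$\Dc_X/\Dc_X\mathcal G$ is generically non-zero. Its symbol is a section $\tau$ of
$(\Sym^j\mathcal Q)^{**}$ for some $j$, and the class of $P\circ g$ has symbol
$g\tau$. So $\tau$ vanishes along $D$, and $D\cdot\alpha\le0$, because the slopes
of $\mathcal Q$ are $\le0$. Hence $\alpha$ is orthogonal to every zero and pole of
a non-zero element of $K'$.

If $\alpha$ is a complete intersection of ample divisors, this forces $K'=\Cb$,
so $X$ is rationally connected. For any $\alpha$ it forces $\mathcal G\ne0$. Let
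$g_1,\dots,g_r$ be a transcendence basis of $K'$. The rational section
$dg_1\wedge\dots\wedge dg_r$ of $\det\mathcal Q^*$ has neither zero nor pole along
a prime divisor whose valuation is trivial on $K'$. So
$c_1(\mathcal Q)\cdot\alpha=0$, and $-K_X\cdot\alpha=c_1(\mathcal G)\cdot\alpha>0$.
By \cite{BDPP}, $-K_X$ is big.
\end{proof}

\end{document}
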